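\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Global uniqueness in planar inverse backscattering\\ for absorbing scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that backscattering data determine a bounded potential or refractive index in the plane whenever it is passive and absorbs, however weakly, along the Lipschitz boundary of its unknown support. The real part is arbitrary: no smallness, sign, smoothness, symmetry, or genericity is required. Any interval of wavenumbers and any arc of directions suffice. We also obtain uniqueness for comparable sectorial coefficients on rough supports. The proof rests on the logarithmic branching of the Green's function, unique factorization of power series, and estimates for orthogonal harmonic polynomials.
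\end{abstract}

\section{Introduction}

In a \emph{backscattering} experiment, one device sends a wave toward an unknown object and records the echo that returns along the same line. The direction and the frequency are then varied. This is how monostatic radar and sonar operate. The data depend on as many variables as the unknown coefficient, so the methods developed for multistatic measurements \cite{colton2019}, which exploit redundancy, do not apply directly.

Whether these data determine a compactly supported potential or refractive index is a long-standing open question \cite{guo2026,rakesh2014}. Eskin and Ralston showed that the backscattering map is locally invertible on a dense open set of potentials, in three dimensions \cite{eskin1989} and in two \cite{eskin1991}; see \cite{melrose2008,stefanov1992} for other generic results. Uniqueness is known for ordered pairs of potentials \cite{stefanov1990}, and Rakesh and Uhlmann proved it for pairs whose difference has controlled angular derivatives \cite{rakesh2014}. They also point out a gap in the general proof proposed in \cite{ramm2010}. Singularities of a planar potential can be recovered \cite{ola2001}. For acoustic media, the uniqueness and stability theorems we know of, including recent ones, require a nearly constant sound speed \cite{stefanov1997,wang1998,wang2026}.

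We settle the question in the plane for scatterers with an absorbing edge. Suppose that a passive potential or contrast vanishes outside a bounded Lipschitz open set, and that its absorption is bounded below near the boundary. Then no other piecewise continuous passive coefficient has the same backscattering data (Corollary~\ref{cor:absorbing}). This is a case of Theorem~\ref{thm:main}, which also covers rough supports and lossless coefficients of one sign. We do not treat lossless coefficients that change sign, or three dimensions.

The proof has four steps. The data determine the response for a whole line of Green's functions (section~\ref{sec:log}). It is enough to recover one bilinear form on harmonic polynomials (section~\ref{sec:form}). If two such forms differ, the leading difference between their orthogonal polynomials is periodic in the degree (section~\ref{sec:matrix}). Growth estimates exclude this (section~\ref{sec:poly}). Applications are given in section~\ref{sec:examples}.

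\section{The logarithm of the wavenumber}\label{sec:log}

Let $V\in L^\infty(\R^2;\C)$ have compact support in an open disc $B$ centered at $0$, of diameter $R$. We consider the two equations
\begin{align}\label{eq:models}
\Delta u+k^2u=Vu\quad\text{(potential)},\qquad \Delta u+k^2(1+V)u=0\quad\text{(medium)}.
\end{align}
Put $\eps=-k^2/4$, and let $\nu=1$ for a potential and $\nu=4\eps$ for a medium. The total field generated by the plane wave with direction $\theta$ solves the Lippmann--Schwinger equation
\begin{align}\label{eq:LS}
u+\nu\,\Phi_k*(Vu)=e^{ik\theta\cdot x},\qquad \Phi_k(x)=\tfrac{i}{4}H_0^{(1)}(k|x|).
\end{align}
Up to a known factor, its far field in the direction $-\theta$ is $\int e^{ik\theta\cdot y}V(y)u(y)\,dy$.

We say that $V$ and $\tl V$, both potentials or both media, \emph{have the same data} if \eqref{eq:LS} is uniquely solvable for both when $k$ lies in some open interval of $(0,\infty)$, and if these far fields agree for such $k$ and for $\theta$ in some open arc. We take $B$ to contain both supports. A tilde marks objects attached to $\tl V$, and $\langle f,g\rangle=\int_Bfg$ is the bilinear pairing. The letters $c$ and $C$ denote positive constants that may depend on $V$ and $\tl V$.

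Identify $x\in\R^2$ with $z\in\C$, and set $e_{\lambda,\mu}=e^{\lambda z+\mu\bar z}$. The plane wave corresponds to $\lambda=ik/(2\theta)$ and $\mu=ik\theta/2$, so that $\lambda\mu=\eps$. From now on $\eps$ always stands for $\lambda\mu$. Let $G_{\eps,\tau}$ and $E_\eps$ be the convolution operators on $L^2(B)$ with kernels
\begin{align}\label{eq:G}
G_{\eps,\tau}(x)=\sum_{n\ge0}\frac{(\eps|x|^2)^n}{n!^2}\Big(\tau+\frac{\gamma_n-\log|x|}{2\pi}\Big),\qquad
E_\eps(x)=\sum_{n\ge0}\frac{(\eps|x|^2)^n}{n!^2},
\end{align}
where $\gamma_n=\sum_{l=1}^n1/l$. The series of the Hankel function gives, with Euler's constant $\gamma$,
\begin{align}
\Phi_k=G_{\eps,\tau(k)},\qquad \tau(k)=\frac i4-\frac{\log(k/2)+\gamma}{2\pi}.
\end{align}
We now let $\tau$ vary freely, and define
\begin{align}
T(\eps,\tau)=V(1+\nu G_{\eps,\tau}V)^{-1},\qquad b(\lambda,\mu,\tau)=\langle T(\eps,\tau)e_{\lambda,\mu},e_{\lambda,\mu}\rangle .
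\end{align}
The measurements are values of $b$ at $\tau=\tau(k)$. Since $\partial_\tau G_{\eps,\tau}=E_\eps$, we have
\begin{align}\label{eq:resolvent}
T(\eps,\tau+t)=T(\eps,\tau)\big(1+t\nu E_\eps T(\eps,\tau)\big)^{-1}.
\end{align}

One turn of $k$ around the origin changes $\Phi_k$ by a multiple of $E_\eps=4\im\Phi_k$. This is the classical mechanism behind the relations between the sheets of the scattering matrix in even dimensions; see \cite{christiansen2016}. Here it gives the data a third variable.

\begin{theorem}[Continuation]\label{thm:cont}
If $V$ and $\tl V$ have the same data, then $b=\tl b$ as meromorphic functions on $\C^3$.
\end{theorem}

\begin{proof}
The operator $G_{\eps,\tau}$ is Hilbert--Schmidt and entire in $(\eps,\tau)$. Hence $d=\det_2(1+\nu G_{\eps,\tau}V)$ and $d\,b$ are entire \cite{simon2005}, and so is $N=d\,\tl d\,(b-\tl b)$. Write $k=e^s$ and $\theta=e^{i\vartheta}$. The function $N(ik/(2\theta),ik\theta/2,\tau(k))$ is entire in $(s,\vartheta)$ and vanishes on an open subset of $\R^2$, so it vanishes identically. Replacing $s$ by $s+2\pi i$ leaves $(\lambda,\mu)$ unchanged and lowers $\tau$ by $i$. Therefore $N(\lambda,\mu,\tau(k)+t)=0$ for all $t\in i\Z$.

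Fix a measured pair $(k,\theta)$, and write $T=T(\eps,\tau(k))$ and $e=e_{\lambda,\mu}$. The operator $E_\eps$ is of trace class. By \eqref{eq:resolvent},
\begin{align}
D(t)=\det(1+t\nu E_\eps T),\qquad D(t)\big(1+b(\lambda,\mu,\tau(k)+t)\big)=\det\big(1+t\nu E_\eps T+\langle T\,\cdot\,,e\rangle e\big)
\end{align}
are entire. Both are bounded by $C\prod_n(1+|t|\varsigma_n)$ with $\sum\varsigma_n<\infty$, so they have exponential type zero. Moreover, $d(\eps,\tau(k)+t)$ is $D(t)$ times a zero-free entire function. Thus $D\tl D(b-\tl b)$ has exponential type zero and vanishes on $i\Z$. By Jensen's formula it is zero. So $N(\lambda,\mu,\cdot)=0$ for all measured pairs, and continuation in $(s,\vartheta)$ gives $N=0$.
\end{proof}

\section{The zero-frequency form}\label{sec:form}

We first describe the coefficients that we consider.

\begin{definition}[Accretive and sectorial coefficients]\label{def:classes}
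The coefficient $V$ is \emph{accretive} if, for some angle $\phi$, the function $w=\re(e^{i\phi}V)$ is nonnegative and is bounded below by a positive constant on some disc. For potentials we require $|\phi|\le\pi/2$. An accretive $V$ is \emph{sectorial} if, in addition, there is a bounded open set $U$, possibly empty, such that $w\ge c$ in a neighborhood of $\partial U$ and $|V|\le Cw$ outside $U$.
\end{definition}

For a passive scatterer we can take $w$ to be the \emph{absorption}, which is $-\im V$ for a potential and $\im V$ for a medium. The real part of $V$ is then unrestricted inside $U$.

Fix a real $\tau_0$ with $e^{2\pi\tau_0}\ge R$. The logarithmic operator $G=G_{0,\tau_0}$ is then nonnegative on $L^2(B)$ \cite[Chap.~I]{landkof1972}. We write
\begin{align}
T_\eps=T(\eps,\tau_0),\qquad \|u\|^2=\int|V||u|^2,
\end{align}
and let $\HH_n$ be the span of $1,z,\bar z,\dots,z^n,\bar z^n$. The operator $T_\eps$ is symmetric for the bilinear pairing.

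\begin{lemma}[Coercivity]\label{lem:coercive}
If $V$ is accretive, then $T_\eps$ is holomorphic near $\eps=0$, and
\begin{align}\label{eq:weak}
|\langle T_0u,\bar u\rangle|\ge C^{-n-1}\sup_B|u|^2,\qquad u\in\HH_n,\ n\ge0.
\end{align}
If $V$ is sectorial, then all harmonic polynomials $u,u'$ satisfy
\begin{align}\label{eq:strong}
|\langle T_0u,\bar u\rangle|\ge c\|u\|^2,\qquad |\langle T_0u,u'\rangle|\le C\|u\|\|u'\|,\qquad \|u\|_{L^2(U)}\le C\|u\|.
\end{align}
\end{lemma}

\begin{proof}
Let $\nu_0\in\{0,1\}$ be the value of $\nu$ at $\eps=0$. Suppose that $v+\nu_0G(Vv)=u$, with $u$ a harmonic polynomial. This formula extends $v$ to a solution of $\Delta v=\nu_0Vv$ in $\R^2$. Since $G\ge0$ and $\nu_0\cos\phi\ge0$,
\begin{align}\label{eq:energy}
\re\big(e^{i\phi}\langle Vv,\bar u\rangle\big)=\int w|v|^2+\nu_0\cos\phi\,\langle G(Vv),\ov{Vv}\rangle\ge\int w|v|^2 .
\end{align}
Let $B_0$ be a disc on which $w\ge c$. We use the standard propagation of smallness for $|\Delta v|\le C|v|$, a consequence of Carleman estimates \cite{lerousseau2012}: for some $\alpha\in(0,1)$,
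\begin{align}\label{eq:threeball}
\|v\|_{L^2(B)}\le C\|v\|_{L^2(B_0)}^\alpha\|v\|_{L^2(2B)}^{1-\alpha}.
\end{align}
If $u=0$, then \eqref{eq:energy} and \eqref{eq:threeball} give $v=0$. By the Fredholm alternative, $1+\nu_0GV$ is invertible. So $T_\eps$ is holomorphic near $0$, and $T_0u=Vv$. For $u\in\HH_n$ we have
\begin{align}
\|v\|_{L^2(2B)}\le C\sup_{2B}|u|\le C^{n+1}\|u\|_{L^2(B)}\le C^{n+1}\|v\|_{L^2(B)}.
\end{align}
Inserting this in \eqref{eq:threeball} gives $\sup_B|u|\le C^{n+1}\|v\|_{L^2(B_0)}$, and \eqref{eq:weak} follows from \eqref{eq:energy}.

Now let $V$ be sectorial. Choose $\psi\in C_c^\infty(U)$ such that $U\cap\{\psi\neq1\}$ is relatively compact in a neighborhood of $\partial U$ on which $w\ge c$. The Carleman estimate $t\|e^{tx_1}g\|_{L^2}\le C\|e^{tx_1}\Delta g\|_{L^2}$ for $g$ supported in $B$, with $t$ large and fixed, gives $\|\psi v\|_{L^2}\le C\|(\Delta-\nu_0V)(\psi v)\|_{L^2}$. Caccioppoli's inequality then yields
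\begin{align}\label{eq:collar}
\|v\|_{L^2(U)}^2\le C\int w|v|^2 .
\end{align}
The same argument with $\nu_0=0$ proves the last bound in \eqref{eq:strong}. By \eqref{eq:energy} and \eqref{eq:collar}, $\|v\|^2\le C|\langle Vv,\bar u\rangle|\le C\|v\|\|u\|$. Also $\|u\|\le C\|v\|$, because $G$ is bounded. The first two bounds follow.
\end{proof}

The next result reduces our problem to recovering $T_0$ on harmonic polynomials. For potentials we use the following theorem, which goes back to Bukhgeim \cite{bukhgeim2008}. On a smooth bounded planar domain, two potentials in $L^p$, $p>2$, are equal if the $H^1$ solutions of the corresponding Schr\"odinger equations have the same Cauchy data \cite[Thm.~2.2]{blasten2015}.

\begin{theorem}[Zero-frequency data]\label{thm:zero}
Let $V$ and $\tl V$ be accretive. If $\langle T_0u,u'\rangle=\langle\tl T_0u,u'\rangle$ for all harmonic polynomials $u,u'$, then $V=\tl V$.
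\end{theorem}

\begin{proof}
For media, $T_0=V$, so $V-\tl V$ is orthogonal to every monomial $z^n\bar z^l$ and hence vanishes.

For potentials, let $v\in H^1(B)$ solve $\Delta v=Vv$. Then $u=v+G(Vv)$ is harmonic in $B$, and $\tl v=u-G\tl T_0u$ solves $\Delta\tl v=\tl V\tl v$. Let $B'\Subset B$ be a disc containing both supports. For $x\in B\setminus\ov{B'}$,
\begin{align}
\tl v(x)-v(x)=\langle(T_0-\tl T_0)u,G_{0,\tau_0}(x-\cdot)\rangle=0,
\end{align}
because $u$ and $G_{0,\tau_0}(x-\cdot)$ are uniform limits of harmonic polynomials on $\ov{B'}$. Exchanging $V$ and $\tl V$, we see that the two sets of Cauchy data coincide.
\end{proof}

\section{The polarization matrix}\label{sec:matrix}

Throughout this section, $V$ and $\tl V$ are accretive and have the same data. We work with the rings of formal series $\OO=\C[[\eps]]$ and $\RR=\C[[\lambda,\mu]]$. For $n\ge0$, put $\omega_n=\lambda^n$ and $\omega_{-n}=\mu^n$. Every element of $\RR$ is, in a unique way, a series in the $\omega_n$ with coefficients in $\OO$. In particular,
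\begin{align}
e_{\lambda,\mu}=\sum_{n\in\Z}\omega_n\varphi_n,\qquad \varphi_n=z^n\sum_{l\ge0}\frac{(\eps|z|^2)^l}{l!\,(n+l)!}\quad(n\ge0),
\end{align}
and $\varphi_{-n}$ is $\varphi_n$ with $z^n$ replaced by $\bar z^n$. Averaging $e_{\lambda,\mu}(x-y)$ over the rotations $(\lambda,\mu)\mapsto(\lambda e^{i\vartheta},\mu e^{-i\vartheta})$ gives $E_\eps(x-y)=\sum_n(-\eps)^{|n|}\varphi_n(x)\varphi_{-n}(y)$. We introduce two symmetric matrices over $\OO$, indexed by $\Z$:
\begin{align}
P_{nl}=\langle T_\eps\varphi_l,\varphi_n\rangle,\qquad J_{nl}=(-\eps)^{|n|}\delta_{n,-l}.
\end{align}
We call $P$ the polarization matrix. Expanding \eqref{eq:resolvent} in $t$ at $\tau_0$ and using Theorem~\ref{thm:cont}, we obtain
\begin{align}\label{eq:moments}
\omega^\top(PJ)^rP\,\omega=\omega^\top(\tl PJ)^r\tl P\,\omega\quad\text{in }\RR,\qquad r\ge0 .
\end{align}

The $m$th \emph{block} is the index set $\{m,-m\}$. On it, $J=(-\eps)^m\sigma$, where $\sigma$ is the $2\times2$ exchange matrix for $m\ge1$ and $\sigma=1$ for $m=0$. A matrix $A$ over $\OO$ is \emph{graded} if $A_{nl}\in\eps^{|l|-|n|}\OO$ whenever $|l|>|n|$. Graded matrices form an algebra, all sums being $\eps$-adically convergent. The following theorem is a version of the slope decomposition of non-Archimedean Fredholm theory \cite{serre1962}; we give a direct proof.

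\begin{theorem}[Block factorization]\label{thm:block}
There is a graded matrix $A$, whose diagonal blocks equal the identity at $\eps=0$, such that
\begin{align}
A^\top JA=J,\qquad P=AHA^\top .
\end{align}
Here $H$ is block diagonal and symmetric, and its blocks $H_m$ are invertible at $\eps=0$.
\end{theorem}

\begin{proof}
By \eqref{eq:weak}, every section $(P_{nl}(0))_{|n|,|l|\le m}$ is invertible. We split off one block at a time. At step $m$ we have a symmetric matrix indexed by $|n|\ge m$, with invertible sections at $\eps=0$. Call it $P$ again, and partition it into the $m$th block and the rest:
\begin{align}
P=\begin{pmatrix}P_{00}&P_{01}\\P_{10}&P_{11}\end{pmatrix},\qquad J=(-\eps)^m\begin{pmatrix}\sigma&0\\0&\eps J'\end{pmatrix}.
\end{align}
Since $P_{00}(0)$ is invertible, $\eps$-adic iteration solves
\begin{align}\label{eq:riccati}
X=(P_{10}\sigma+\eps P_{11}J'X)(P_{00}\sigma+\eps P_{01}J'X)^{-1}.
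\end{align}
Define
\begin{align}
Z=\begin{pmatrix}0&-\eps\sigma X^\top J'\\X&0\end{pmatrix},\qquad A^{(m)}=(1+Z)(1-Z^2)^{-1/2}.
\end{align}
The matrix $Z$ is graded, and $Z^2$ is $\eps$ times a graded matrix, so the binomial series converges. Since $Z^\top J=-JZ$, the matrix $A^{(m)}$ preserves $J$, and its inverse is $(1-Z)(1-Z^2)^{-1/2}$.

Let $P'=(A^{(m)})^{-1}P(A^{(m)})^{-\top}$. Then $P'J=(A^{(m)})^{-1}PJA^{(m)}$. By \eqref{eq:riccati}, the lower left block of $(1-Z)PJ(1+Z)$ vanishes. As $Z^2$ is block diagonal, the lower left block of $P'$ vanishes too, and by symmetry $P'$ is block diagonal. At $\eps=0$, its two blocks are $P_{00}(0)$ and the Schur complement of $P_{00}(0)$. The latter has invertible sections, so we can proceed to step $m+1$.

Extend each $A^{(m)}$ by the identity, and let $A=A^{(0)}A^{(1)}\cdots$. Each column is changed by finitely many factors only, so $A$ is well defined, is graded, and preserves $J$. After step $m$, the part not yet diagonalized contributes $O(\eps^{m+1-|n|})$ to $P_{nl}$. Hence $P=AHA^\top$.
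\end{proof}

The matrix $L=A(0)$ is block lower triangular with identity diagonal blocks. Let $M=L^{-1}$. Since $J^{-1}A^\top J$ is a graded left inverse of $A$,
\begin{align}\label{eq:inverse}
A_{-l,-n}=(-\eps)^{|n|-|l|}\big(M_{nl}+O(\eps)\big),\qquad |l|\le|n|.
\end{align}
We encode the columns of $A$ by the series $a_l=\sum_nA_{nl}\omega_n\in\RR$. Each $a_l$ equals $\omega_l$ plus terms of higher total degree, and
\begin{align}\label{eq:axes}
a_l(\lambda,0)=\sum_{n\ge0}L_{nl}\lambda^n,\qquad a_l(0,\mu)=\sum_{n\ge0}L_{-n,l}\,\mu^n .
\end{align}

\begin{theorem}[Common factors]\label{thm:factors}
We have $H(0)=\tl H(0)$. Moreover, $\tl a_n=\rho_na_n$ for all $n\in\Z$, where $\rho_n\in\RR$ has constant term $1$, $\rho_0=1$, and $\rho_{-n}=1/\rho_n$.
\end{theorem}

\begin{proof}
Let $\mathbf a_m$ be the column vector of the $a_l$ in the $m$th block, and put
\begin{align}
s_{m,r}=\mathbf a_m^\top(H_m\sigma)^rH_m\mathbf a_m,\qquad r\in\Z .
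\end{align}
By Theorem~\ref{thm:block}, equation \eqref{eq:moments} reads $\sum_m(-\eps)^{mr}(s_{m,r}-\tl s_{m,r})=0$ for $r\ge0$.

We claim that $s_{m,r}=\tl s_{m,r}$ for all $m\ge0$ and $r\in\Z$. Suppose that this holds for the blocks before $m$. Then $s_{m,r}-\tl s_{m,r}\in\eps^r\RR$ for $r\ge0$. This sequence satisfies the linear recurrence with characteristic polynomial $\det(t-H_m\sigma)\det(t-\tl H_m\sigma)$, whose constant term is a unit of $\OO$. Running the recurrence backward, we express any given term as an $\OO$-linear combination of terms with arbitrarily large index. That term therefore lies in every power of $\eps\RR$, and is zero.

The lowest-degree part of $s_{m,0}$ gives $H_m(0)=\tl H_m(0)$. The case $r=-1$ gives $a_ma_{-m}=\tl a_m\tl a_{-m}$. For $m=0$ this means $a_0=\tl a_0$. Let $m\ge1$. The ring $\RR$ has unique factorization. The lowest-degree part of an irreducible factor of $a_m$ is a constant times a positive power of $\lambda$, while that of $\tl a_{-m}$ is $\mu^m$. So $a_m$ and $\tl a_{-m}$ are coprime, and $a_m$ divides $\tl a_m$. The quotient $\rho_m$ has constant term $1$, and then $\tl a_{-m}=a_{-m}/\rho_m$.
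\end{proof}

Suppose that $L\neq\tl L$. By \eqref{eq:axes}, the series $\rho_n(\lambda,0)-1$ and $\rho_n(0,\mu)-1$ are not all zero. Let $j\ge1$ be the smallest of their orders. Reflecting both coefficients in the real axis exchanges $\lambda$ and $\mu$, so we may assume that in
\begin{align}\label{eq:chi}
\rho_n(\lambda,0)=1+\chi_n\lambda^j+O(\lambda^{j+1})
\end{align}
we have $\chi_n\ne0$ for some $n$. Since $\chi_{-n}=-\chi_n$, we may take $n\ge1$. We also put
\begin{align}
c_n(\lambda)=\sum_{i=0}^n(-\lambda)^iM_{n,n-i},\qquad n\ge1 .
\end{align}

\begin{theorem}[Periodicity]\label{thm:periodic}
Suppose that $L\ne\tl L$. Then $\tl M_{nl}=M_{nl}$ for $|n|-|l|<j$, and
\begin{gather}
\tl M_{n,n-j}-M_{n,n-j}=-\chi_{n-j}\quad(n\ge j),\qquad \tl M_{n,j-n}=M_{n,j-n}\quad(n>j),\label{eq:band}\\
\tl c_n\equiv c_n/\rho_n(\lambda,0)\pmod{\lambda^n}.\label{eq:c}
\end{gather}
Moreover, $\chi_n=(-1)^j\chi_{n-j}$ for all $n\ge j$, and $j\ge3$.
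\end{theorem}

\begin{proof}
By \eqref{eq:axes} and Theorem~\ref{thm:factors}, $\tl L_{nl}=L_{nl}$ for $|n|-|l|<j$. If $n=|l|+j$, then $\tl L_{nl}-L_{nl}$ equals $\chi_l$ for $l\ge0$ and $0$ for $l<0$. The identity $\tl M-M=-\tl M(\tl L-L)M$ now gives the first assertion and \eqref{eq:band}.

By \eqref{eq:inverse},
\begin{align}
a_{-n}\equiv\mu^nc_n(\lambda)+\lambda^nv_n(\mu)\pmod{(\lambda^{n+1},\mu^{n+1})},
\end{align}
where $v_n$ is a polynomial of degree less than $n$ with $v_n(0)=0$. Dividing by $\rho_n$ gives
\begin{align}\label{eq:divided}
\tl a_{-n}\equiv\mu^n\frac{c_n(\lambda)}{\rho_n(\lambda,0)}+\lambda^n\frac{v_n(\mu)}{\rho_n(0,\mu)}\pmod{(\lambda^{n+1},\mu^{n+1})},
\end{align}
which implies \eqref{eq:c}. For $n\ge j$, compare the coefficients of $\lambda^j\mu^n$ in $\tl a_{-n}$ and $a_{-n}$. The last term of \eqref{eq:divided} does not contribute to their difference. This is clear for $n>j$, and for $n=j$ it holds because $v_n(\mu)(1/\rho_n(0,\mu)-1)=O(\mu^{j+1})$. Thus $(-1)^j(\tl M_{n,n-j}-M_{n,n-j})=-\chi_n$. With \eqref{eq:band}, we obtain $\chi_n=(-1)^j\chi_{n-j}$.

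Since $\chi_0=0$, the case $j=1$ is impossible. Suppose that $j=2$, so that $\chi_1\ne0$. Let $\kappa$ be the coefficient of $\eps$ in $A_{1,-1}$, which is the coefficient of $\lambda^2\mu$ in $a_{-1}$. The coefficient of $\eps^2$ in $(A^\top JA)_{-1,-1}=0$ gives
\begin{align}
2\kappa=M_{1,0}^2+2L_{2,-1}L_{-2,-1}.
\end{align}
These entries are the same for $V$ and $\tl V$, so $\tl\kappa=\kappa$. On the other hand, $\rho_1$ has no linear terms, and $\tl a_{-1}=a_{-1}/\rho_1$ gives $\tl\kappa-\kappa=-\chi_1$. This is a contradiction.
\end{proof}

\section{The orthogonal harmonic polynomials}\label{sec:poly}

We keep the assumptions of the previous section. If $L\neq\tl L$, then Theorem~\ref{thm:periodic} provides an arithmetic progression $\mathcal P$ of positive integers, with step $j$, on which $|\chi_n|$ equals a constant $\chi>0$. Our goal is to exclude this.

Define $p_n=|n|!\sum_lM_{nl}\varphi_l|_{\eps=0}$. For $n\ge1$, we have $p_n\in z^n+\HH_{n-1}$ and $p_{-n}\in\bar z^n+\HH_{n-1}$. Since $P(0)=LH(0)L^\top$,
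\begin{align}
\langle T_0p_n,p_l\rangle=|n|!\,|l|!\,H_{nl}(0).
\end{align}
In particular, $p_{\pm n}$ is orthogonal to $\HH_{n-1}$ for this form. As $\ov{p_n}-p_{-n}\in\HH_{n-1}$ and $H(0)=\tl H(0)$,
\begin{align}\label{eq:pivots}
\langle T_0p_n,\ov{p_n}\rangle=\langle\tl T_0\tl p_n,\ov{\tl p_n}\rangle .
\end{align}
If $V$ is sectorial and $u\in z^n+\HH_{n-1}$, then $\langle T_0p_n,\ov{p_n}\rangle=\langle T_0p_n,\bar u\rangle$. By \eqref{eq:strong},
\begin{align}\label{eq:cea}
\|p_n\|\le C\|u\|,\qquad\text{and in particular}\quad\|p_n\|\le CR^n .
\end{align}

We begin with the case in which one coefficient dominates the other.

\begin{theorem}[Comparable coefficients]\label{thm:comparable}
If $V$ and $\tl V$ are sectorial and $|V|\le C|\tl V|$ outside $\tl U$, then $L=\tl L$.
\end{theorem}

\begin{proof}
By \eqref{eq:strong} for $\tl V$, we have $\|u\|^2\le C|\langle\tl T_0u,\bar u\rangle|$ for every harmonic polynomial $u$. So \eqref{eq:pivots} gives $\|\tl p_n\|\le C\|p_n\|$. Suppose that $L\neq\tl L$. By \eqref{eq:band}, for $n>j$,
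\begin{align}
\tl p_n-p_n\in-\chi_{n-j}\frac{n!}{(n-j)!}\,z^{n-j}+\HH_{n-j-1}.
\end{align}
Applying \eqref{eq:cea} in degree $n-j\in\mathcal P$, we get
\begin{align}
\chi\,\frac{n!}{(n-j)!}\,\|p_{n-j}\|\le C\|\tl p_n-p_n\|\le C\|p_n\|.
\end{align}
Multiplying these inequalities along $\mathcal P$ gives $\|p_n\|\ge c^nn!$, which contradicts \eqref{eq:cea}.
\end{proof}

When the supports are unrelated, we compare $p_n$ with a holomorphic orthogonal polynomial. For this we need a weak, weighted form of the inequality of Friedrichs for conjugate harmonic functions \cite{costabel2015,friedrichs1937}. Examples are given in section~\ref{sec:examples}.

\begin{definition}[Regular weights]\label{def:regular}
A bounded, compactly supported function $\varpi\ge0$ is \emph{regular} if there is a subspace of finite codimension in $\C[z]$ such that
\begin{align}
\int|f|^2\varpi\le C\int|f+\bar g|^2\varpi
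\end{align}
for all $f$ in that subspace and all $g\in\C[z]$.
\end{definition}

Let $Q_n\in\C[z]$ be the monic orthogonal polynomials for the norm $\|\cdot\|$, and put
\begin{align}
\eta_n=\|Q_n\|,\qquad h_n=\min\big\{\|\alpha z^n+\beta\bar z^n+u\|:\ |\alpha|^2+|\beta|^2=1,\ u\in\HH_{n-1}\big\},
\end{align}
with $h_0=\eta_0$. The ratios $K_n=\eta_n/h_n$ are at least $1$.

\begin{lemma}[Good degrees]\label{lem:good}
Let $|V|$ be regular. For any infinite arithmetic progression of positive integers, there are a constant $K$ and infinitely many $n$ in the progression such that
\begin{align}\label{eq:good}
K_nK_{n-1}\cdots K_{n-i}\le K^{i+1},\qquad 0\le i\le n .
\end{align}
\end{lemma}

\begin{proof}
We compute the Gram determinant $\Delta_N$ of $1,z,\bar z,\dots,z^N,\bar z^N$ in two ways. First we orthogonalize by degree. Each degree $n\geq 1$ contributes a $2\times2$ Gram matrix with smallest eigenvalue $h_n^2$ and trace at most $2\eta_n^2$. Hence
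\begin{align}\label{eq:upper}
\Delta_N\le\eta_0^2\prod_{n=1}^N2\eta_n^2h_n^2 .
\end{align}

Next we orthogonalize $1,\bar z,\dots,\bar z^N$ first. Then $\Delta_N$ is $\prod_{n=0}^N\eta_n^2$ times the determinant, in the basis $z,\dots,z^N$, of the Hermitian form
\begin{align}
f\mapsto\min_{\deg g\le N}\|f+\bar g\|^2 .
\end{align}
By regularity, this form is at least $c\|f\|^2$ on a subspace whose codimension is bounded independently of $N$. It is at least $C^{-N}\|f\|^2$ everywhere, because $|V|\ge c$ on a disc, so that the coefficients of any $u\in\HH_N$ are bounded by $C^N\|u\|$. The Gram determinant of $z,\dots,z^N$ is at least $\prod_{n=1}^N\eta_n^2$. The min--max principle therefore gives $\Delta_N\ge C^{-N}\prod_{n=1}^N\eta_n^4$. With \eqref{eq:upper}, we obtain
\begin{align}
\sum_{n\le N}\log K_n\le CN .
\end{align}

Each $n\le N$ that violates \eqref{eq:good} is the right endpoint of an interval on which the mean of $\log K_l$ exceeds $\log K$. Selecting such intervals greedily from the right, we cover all these $n$ by disjoint intervals. Their total length is at most $CN/\log K$. For $K$ large, the exceptional integers have upper density smaller than the density of the progression.
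\end{proof}

In the next theorem, the second coefficient is only assumed to be accretive.

\begin{theorem}[One regular coefficient]\label{thm:regular}
If $V$ is sectorial and $|V|$ is regular, then $L=\tl L$.
\end{theorem}

\begin{proof}
Suppose that $L\ne\tl L$, and take a large $n\in\mathcal P$ satisfying \eqref{eq:good}. All constants below are independent of $n$. The polynomial $Q_l$ is the characteristic polynomial of the compression $\mathsf Z_l$ of multiplication by $z$ to polynomials of degree less than $l$. In particular, its zeros lie in $B$. Let $z_*$ be the centroid of the zeros of $Q_n$, and put $\zeta=z-z_*$.

Let $f_n$ be the holomorphic part of $p_n$. Let $\ell_n(u)$ be the coefficient of $p_n$ when a harmonic polynomial $u$ is expanded in the basis $(p_l)$. We consider two polynomials in $\lambda$ with constant term $1$:
\begin{align}
F(\lambda)=\sum_{i<n}(-\lambda)^i\frac{f_n^{(n-i)}(z_*)}{n!},\qquad
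W(\lambda)=\sum_{i<n}\lambda^i\frac{n!\,\ell_n(\zeta^{n+i})}{(n+i)!}.
\end{align}
We define $\tl F$ and $\tl W$ in the same way, with the same point $z_*$. Since $f_n^{(n-i)}(0)=n!M_{n,n-i}$ for $i<n$, and $\ell_n(z^N)=N!L_{Nn}/n!$, we have
\begin{align}
F\equiv e^{-\lambda z_*}c_n(\lambda),\qquad W\equiv e^{-\lambda z_*}\lambda^{-n}a_n(\lambda,0)\pmod{\lambda^n}.
\end{align}
Hence \eqref{eq:c} and Theorem~\ref{thm:factors} give
\begin{align}\label{eq:product}
\tl F\equiv F/\rho_n(\lambda,0),\qquad \tl F\,\tl W\equiv FW\pmod{\lambda^n}.
\end{align}

\emph{Step 1: the coefficients of $F$.} Write
\begin{align}
p_n=Q_n+\sum_{i=1}^n\big(\alpha_iQ_{n-i}+\beta_i\ov{Q_{n-i}}\big),\qquad\beta_n=0,
\end{align}
and let $r_i\in\HH_{n-i}$ be the part of the sum with indices at least $i$. Then $\|r_1\|\le C\eta_n$ by \eqref{eq:cea}. Also $|\alpha_i|,|\beta_i|\le\|r_i\|/h_{n-i}$, so that $\|r_{i+1}\|\le3K_{n-i}\|r_i\|$. Since $\eta_n\le R^i\eta_{n-i}$, condition \eqref{eq:good} yields $|\alpha_i|\le C^i$.

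Consider the circle $|\zeta|=\sqrt n$, and assume that $\sqrt n\geq2R$. The zeros of $Q_n$, measured from $z_*$, have modulus at most $R$ and sum zero. Therefore, on this circle,
\begin{align}\label{eq:Qsize}
e^{-R^2}n^{n/2}\le|Q_n|\le e^{R^2}n^{n/2}.
\end{align}
By Cramer's rule, $Q_{l-1}/Q_l$ is a diagonal entry of $(z-\mathsf Z_l)^{-1}$, so its modulus is at most $1/(\sqrt n-R)$. Up to an additive constant, $f_n=Q_n+\sum\alpha_iQ_{n-i}$, and this sum is bounded by $Cn^{n/2}$ on the circle. Cauchy's estimates give $|f_n^{(n-i)}(z_*)|\le C(n-i)!\,n^{i/2}$ for $i<n$. Since $(n-i)!/n!\le(e/n)^i$, the coefficient of $\lambda^i$ in $F$ is at most $C(e/\sqrt n)^i$ in modulus.

\emph{Step 2: the coefficients of $W$.} Let $\Pi u\in\HH_n$ be the part with $|l|\le n$ of the expansion of $u$ in the basis $(p_l)$. Then
\begin{align}\label{eq:galerkin}
\langle T_0\Pi u,\ov{\Pi u}\rangle=\langle T_0u,\ov{\Pi u}\rangle ,
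\end{align}
so $\|\Pi u\|\le C\|u\|$. As $\ell_n(u)$ is the coefficient of $z^n$ in $\Pi u$, we get $|\ell_n(u)|\le C\|u\|/h_n$. Euclidean division gives $\zeta^{n+i}\in Q_nS_i+\HH_{n-1}$, where
\begin{align}
S_i=\frac1{2\pi\sqrt{-1}}\oint_{|\xi|=\sqrt n}\frac{\xi^{n+i}\,d\xi}{Q_n(z_*+\xi)\,(\xi-\zeta)} .
\end{align}
By \eqref{eq:Qsize}, $|S_i|\le Cn^{i/2}$ on $B$. Thus $|\ell_n(\zeta^{n+i})|\le CK_nn^{i/2}\le Cn^{i/2}$, and the coefficient of $\lambda^i$ in $W$ is at most $Cn^{-i/2}$ in modulus.

\emph{Step 3: the coefficients of $\tl F$ and $\tl W$.} Here we only use \eqref{eq:weak} for $\tl V$. Together with \eqref{eq:pivots} and \eqref{eq:cea}, it gives $\sup_B|\tl p_n|\le C^n$. Together with \eqref{eq:galerkin} for $\tl V$, it gives $|\tl\ell_n(u)|\le C^n\sup_B|u|$. Hence the coefficients of $\lambda^i$ in $\tl F$ and $\tl W$ are at most $C^nn^{-i}$ in modulus.

\emph{Step 4: a zero-free disc.} By Steps 1 and 2, there is $\delta\in(0,1)$, independent of $n$, with the following property. On the disc $|\lambda|\le\delta\sqrt n$, both $F$ and the part of $FW$ of degree less than $n$ lie within $1/4$ of $1$. By \eqref{eq:product}, $\tl F\tl W$ has the same part of degree less than $n$. By Step 3, its remaining part is $O(n^2C^{2n}n^{-n/2})$ on this disc, which tends to zero.

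So $F$ and $\tl F$ have no zeros in the disc, and both are bounded there by $C^n$. By the Borel--Carath\'eodory inequality, the coefficients of $\lambda^j$ in $\log F$ and $\log\tl F$ are $O(n^{1-j/2})$. By \eqref{eq:chi} and \eqref{eq:product}, their difference is $\chi_n$. Since $j\ge3$, letting $n\to\infty$ gives $\chi=0$, a contradiction.
\end{proof}

We can now state and prove the main result.

\begin{theorem}[Uniqueness for backscattering]\label{thm:main}
Let $V$ and $\tl V$ be two potentials, or two media, with the same backscattering data on an interval of wavenumbers and an arc of directions. Suppose that $V$ is sectorial and that one of the following conditions holds:
\begin{enumerate}
\item[\rm(a)] $|V|$ is regular and $\tl V$ is accretive;
\item[\rm(b)] $\tl V$ is sectorial and $|V|\le C|\tl V|$ outside $\tl U$.
\end{enumerate}
Then $V=\tl V$.
\end{theorem}

\begin{proof}
We have $L=\tl L$ by Theorem~\ref{thm:regular} or Theorem~\ref{thm:comparable}, and $H(0)=\tl H(0)$ by Theorem~\ref{thm:factors}. Hence $P(0)=\tl P(0)$. This says that $T_0$ and $\tl T_0$ define the same form on harmonic polynomials, and Theorem~\ref{thm:zero} applies.
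\end{proof}

\section{Examples}\label{sec:examples}

\paragraph{Regular weights.}
Let $\Omega$ be a bounded Lipschitz open set and let $\varrho$ be the distance to $\partial\Omega$. Suppose that $\varpi$ is bounded, vanishes outside $\Omega$, and is comparable to $\varrho^s$ in $\Omega$ near $\partial\Omega$, for some $s\ge0$. Then $\varpi$ is regular.

To see this, note that by the maximum principle the weights $\varpi$ and $\varrho^s1_\Omega$ define equivalent norms on harmonic functions. The interior gradient estimate for $u=f+\bar g$ gives $\int_\Omega\varrho^{s+2}|f'|^2\le C\int_\Omega\varrho^s|u|^2$. Hardy's inequality \cite[sect.~8]{kufner1985} gives, for some compact set $\Omega'\subset\Omega$,
\begin{align}
\int_\Omega\varrho^s|f|^2\le C\int_\Omega\varrho^{s+2}|f'|^2+C\int_{\Omega'}|f|^2 .
\end{align}
If $f$ vanishes at a fixed point of each component of $\Omega$, the last term is bounded by a multiple of the preceding one. These are finitely many linear conditions on $f$.

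Every radial weight is regular too, since polynomials that vanish at its center are orthogonal to antiholomorphic ones. Finally, any weight comparable to a finite sum of regular weights is regular, as we see by intersecting the subspaces in Definition~\ref{def:regular}. This includes finite sums of the usual smooth bump functions.

\paragraph{Absorbing scatterers.}
Call a coefficient \emph{passive} if its absorption is nonnegative. We obtain the result announced in the introduction.

\begin{corollary}[Absorbing edge]\label{cor:absorbing}
Let $V$ be bounded and passive, and let it vanish outside a bounded Lipschitz open set $\Omega$. Suppose that its absorption is bounded below by a positive constant in $\Omega$ near $\partial\Omega$. Let $\tl V$ be any bounded, compactly supported, passive coefficient that is real, or whose absorption is bounded below by a positive constant on some disc. If $V$ and $\tl V$ have the same data, then $V=\tl V$.
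\end{corollary}

\begin{proof}
The coefficient $V$ is sectorial, with $U=\{x\in\Omega:\varrho(x)>\varrho_0\}$ for a small $\varrho_0$. The weight $|V|$ is regular, with $s=0$. If $\tl V$ absorbs on a disc, it is accretive, and Theorem~\ref{thm:main}(a) applies.

It remains to exclude a real $\tl V$. Choose $\mu=\bar\lambda\ne0$ and a real $\tau$ at which $b$ and $\tl b$ are both defined. Then $e_{\lambda,\mu}$, $\nu$, and the kernel $G_{\eps,\tau}$ are real, so $\tl b$ is real. As in \eqref{eq:energy}, $\im b=\int\im V\,|v|^2$, where $v=(1+\nu G_{\eps,\tau}V)^{-1}e_{\lambda,\mu}$. This is nonzero by unique continuation, which contradicts Theorem~\ref{thm:cont}.
\end{proof}

\paragraph{A lossless target inside an absorbing ring.}
Let $V_0$ be an arbitrary real, bounded, compactly supported potential, and let $\mathcal A$ be an annulus that surrounds its support. By Corollary~\ref{cor:absorbing}, the data of $V_0-i\kappa1_{\mathcal A}$ determine $V_0$, for every $\kappa>0$. The ring may be as thin and as weak as we like, and it need not be known. The same holds for media.

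\paragraph{Rough supports.}
Let $S$ be any bounded measurable set that contains a disc. Consider bounded coefficients that vanish outside $S$ and whose absorption is bounded below on $S$ by a positive constant. Any two of them are sectorial, with $U=\emptyset$, and have comparable moduli. By Theorem~\ref{thm:main}(b), they are determined by their data. Taking $\phi=0$ gives the same conclusion for potentials and contrasts that are positive and bounded away from zero on $S$, and $\phi=\pi$ gives it for negative contrasts.

\section{Conclusions}

We have shown that planar backscattering data determine a passive scatterer with an absorbing Lipschitz edge, whatever its real part. The logarithm in the Green's function yields one product of two power series for each angular order (Theorem~\ref{thm:factors}). The freedom left in splitting these products is periodic in the order (Theorem~\ref{thm:periodic}), and it is incompatible with the growth of the orthogonal polynomials (Theorems~\ref{thm:comparable} and~\ref{thm:regular}).

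Three questions remain. For a real potential that changes sign, the sections of the polarization matrix may be singular, and our argument does not apply without the absorbing ring. In three dimensions the Green's function has no logarithmic branch point, so Theorem~\ref{thm:cont} has no direct analogue. Finally, the proof relies on analytic continuation and gives no stability estimate.

\end{document}
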